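\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\torso}{\mathrm{torso}}

\title{Approximating Treewidth in\\ Fully Polynomial Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Algorithms for graphs of small treewidth usually need a tree decomposition of their input. For an $n$-vertex graph of treewidth $k$, the known methods that find one in time linear in $n$ are exponential in $k$, either in their running time or in the width they return.

This paper removes the exponential dependence. The main result is an algorithm that runs in $k^{O(1)}n$ time and finds a decomposition of width $O(k\log k)$ deterministically, or of width $O(k\sqrt{\log k})$ with randomization. The latter matches the best width known in unrestricted polynomial time. It improves on the width $O(k^2)$ that Fomin et al.\ obtain in $O(k^7n\log n)$ time. We also obtain width $k^{O(1)}$ in expected time $O(n+m)$ on graphs with $m$ edges, with no dependence on $k$. The best width previously known in that time was $2^{O(k)}$.
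\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a graph with $n$ vertices and $m$ edges. A \emph{tree decomposition} of $G$ is a tree whose nodes carry subsets of $V$, called \emph{bags}. The bags containing any one vertex must form a nonempty subtree, and the two ends of each edge must share a bag. The \emph{width} is the largest bag size minus one, and the \emph{treewidth} $\tw(G)$ is the least possible width.

Given $G$ and an integer $k\ge2$, we want either to build a decomposition of width not much larger than $k$, or to \emph{reject}, that is, to report that $\tw(G)>k$. This should take no longer than using the decomposition afterwards. For example, a linear system whose pattern of nonzeros has treewidth $k$ can be solved with $k^{O(1)}n$ field operations once a decomposition of width $k^{O(1)}$ is supplied~\cite{FLPSW}. No method was known for finding the decomposition within the same bound.

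We treat the problem under two time bounds.

\subsection{Fully Polynomial Problem}

\begin{definition}
An algorithm runs in \emph{fully polynomial linear time} if its running time is $O(k^cn)$ for an absolute constant $c$.
\end{definition}

Bodlaender~\cite{Bod} computes treewidth exactly in $2^{O(k^3)}n$ time. In $2^{O(k)}n$ time, Bodlaender et al.~\cite{BDDFLP} obtain width $5k+4$ and Korhonen~\cite{Kor} obtains width $2k+1$. In polynomial time, Amir~\cite{Amir} obtains width $O(k\log k)$, and Feige, Hajiaghayi and Lee~\cite{FHL} obtain $O(k\sqrt{\log k})$. Bonnet~\cite{Bon} recently showed that width $O(k)$ cannot be achieved in polynomial time unless $\mathrm P=\mathrm{NP}$.

Fomin, Lokshtanov, Pilipczuk, Saurabh and Wrochna~\cite{FLPSW} came closest to combining the two kinds of bound, with width $O(k^2)$ in $O(k^7n\log n)$ time. Later algorithms based on fast flow computations~\cite{BPS,DY} are also superlinear in $n$, and their approximation ratios grow with $n$. To our knowledge it has remained open whether any width polynomial in $k$ is attainable in fully polynomial linear time.

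We show that it is. Our algorithm achieves width $O(k\log k)$ deterministically and $O(k\sqrt{\log k})$ with randomization (Theorem~\ref{thm:main}). On the way we obtain width $10k+9$ in deterministic time $k^{O(1)}n+2^{k^{O(1)}}$ (Theorem~\ref{thm:constant}). The exponents of $k$ are large, and we have not tried to reduce them.

\subsection{Truly Linear Problem}

One can also ask for time $O(n+m)$ with a constant that does not depend on $k$. Bumpus et al.~\cite{BDE} proposed the study of such \emph{truly linear} bounds. Korhonen, Lokshtanov and Saurabh~\cite{KLS} obtained width $2^{O(k)}$ in $O(n+m)$ time, as a step towards a truly linear form of Courcelle's theorem. We obtain width $k^{O(1)}$ (Section~\ref{sec:linear}). Our algorithm is randomized: it never errs, and its expected running time is $O(n+m)$.

\subsection{Main Ideas}

We start from the idea that Khuller, Raghavachari and Young~\cite{KRY} used to design routing trees. Each separator in a recursion is chosen to balance the \emph{boundary} of the current subproblem. The inherited boundary then decays geometrically, and the cost stays within a constant factor of a single separator, however deep the recursion goes. For tree decompositions this principle goes back to Robertson and Seymour~\cite{RS}; Reed~\cite{Reed} combined it with balancing by size.

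We split boundaries in two places. The first is a recursion that runs in $(k\log n)^{O(1)}n$ time. This is already fast enough if $n\le2^{k^{O(1)}}$. A larger graph is cut into pieces of size $2^{k^{O(1)}}$, and these are split until no small separator divides a boundary. The first recursion handles the interiors of the pieces. The boundaries form a graph of treewidth $O(k)$ that is exponentially smaller than $G$, so an exponential algorithm can be run on it.

The second use needs exact solutions of a hard separator problem. The cut-covering theorem of Kratsch and Wahlstr\"om~\cite{KW} reduces each instance to $k^{O(1)}$ vertices. There are only $2^{k^{O(1)}}$ instances of that size, so in a large graph we can afford to solve each by exhaustive search and remember the answer, as in the classical table-lookup method.

\section{Preliminaries}

We use a RAM with $\Theta(\log n)$-bit words. A randomized algorithm may draw a random word in unit time. Graphs are simple and are given by adjacency lists, and we assume $2\le k<n$. For a vertex set $C$, let $N(C)$ be the set of vertices outside $C$ that have a neighbor in $C$.

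\begin{definition}
A \emph{separation} of a graph $H$ is a partition $(A,S,B)$ of its vertices, with empty parts allowed, such that no edge joins $A$ to $B$. Its \emph{order} is $|S|$. For $W\subseteq V(H)$, a set $S$ is an \emph{$\alpha$-separator of $W$} if every component of $H-S$ contains at most $\alpha|W|$ vertices of $W$.
\end{definition}

We use four standard facts.
\begin{itemize}
\item[(F1)] Taking minors does not increase treewidth. A graph of treewidth at most $k$ is \emph{$k$-degenerate}: its vertices can be ordered so that each has at most $k$ later neighbors. Such an order can be found in linear time if it exists. In particular, we may reject any graph with more than $kn$ edges.

\item[(F2)] Every clique lies in a bag. To find the bag in a rooted decomposition, take the highest bag of each vertex of the clique and choose the deepest of these.

\item[(F3)] For every vertex set $W$, some bag is a $\frac12$-separator of $W$. It can be found in time linear in the size of the decomposition.

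\item[(F4)] A decomposition of width $w$ gives, in time linear in its size, an elimination ordering of width at most $w$. Such an ordering gives, in $w^{O(1)}n$ time, a rooted binary decomposition of width at most $w$ with $O(n)$ nodes. Restricting the ordering to a subgraph does not increase its width. Hence an $h$-vertex subgraph \emph{inherits} a binary decomposition of width at most $w$ with $O(h)$ nodes, computable in $w^{O(1)}h+O(h\log h)$ time.
\end{itemize}

We also use three published results. The first is due to Feige, Hajiaghayi and Lee~\cite{FHL}.

\begin{theorem}\label{thm:FHL}
Suppose $W\subseteq V(H)$ has a $\frac23$-separator of size at most $k+1$. A randomized polynomial-time algorithm finds, with probability at least $\frac12$, a $\frac34$-separator of $W$ of size $O(k\sqrt{\log k})$.
\end{theorem}

The second is due to Korhonen~\cite{Kor}.

\begin{theorem}\label{thm:Kor}
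Given an $h$-vertex graph $H$ and an integer $t$, a deterministic algorithm running in $2^{O(t)}h$ time either finds a tree decomposition of width at most $2t+1$ or determines that $\tw(H)>t$.
\end{theorem}

The third is due to Kratsch and Wahlstr\"om~\cite{KW}. A vertex cut between two sets is allowed to contain vertices of those sets.

\begin{theorem}\label{thm:KW}
For every graph $H$ and $T\subseteq V(H)$ there is a set $Z\supseteq T$ of $O(|T|^3)$ vertices with the following property. For all disjoint $T_1,T_2,T_3\subseteq T$, some minimum vertex cut between $T_1$ and $T_2$ in $H-T_3$ is contained in $Z$. Such a set can be found with failure probability at most $\delta$ in time polynomial in $|V(H)|$ and $\log(1/\delta)$.
\end{theorem}

\begin{definition}
For $Z\subseteq V(H)$, the graph $\torso(H,Z)$ has vertex set $Z$. Two vertices are adjacent in it if $H$ has a path between them with no internal vertex in $Z$.
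\end{definition}

For $S\subseteq Z$, two vertices of $Z\setminus S$ are connected in $H-S$ exactly when they are connected in $\torso(H,Z)-S$. So a separation $(A,S,B)$ of $H$ with $S\subseteq Z$ restricts to a separation of the torso. Conversely, a separation of the torso extends, in linear time, to a separation of $H$ with the same $S$.

\section{Fully Polynomial Problem}

Given a procedure that finds balanced separators of size at most $s$, where $k+1\le s=O(k\log k)$, our algorithm builds a decomposition with bags of size at most $10s$. Throughout this section,
\[
b=10s \qquad\text{and}\qquad w=(k+1)b.
\]

\subsection{Lower Bounds}

We give three necessary conditions for $\tw(G)\le k$. The algorithm rejects when one of them fails.

\begin{lemma}\label{lem:sep}
Let $\tw(G)\le k$, let $H$ be a subgraph of $G$, and let $W\subseteq V(H)$. Then $W$ has a $\frac12$-separator in $H$ of size at most $k+1$. Moreover, $H$ has a separation $(A,S,B)$ of order at most $k+1$ with $|A\cap W|,|B\cap W|\le\frac23|W|$.
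\end{lemma}

\begin{proof}
The separator $S$ comes from (F1) and (F3). Put the components of $H-S$ into $A$ in decreasing order of their share of $W$, until $|A\cap W|\ge|W|/3$ or none is left. The remaining components form $B$.
\end{proof}

The second condition concerns a graph $Q$ with a vertex cover $X$. For each $y\notin X$, \emph{list} its first $\min(\deg y,k+2)$ neighbors. The following \emph{claiming process} builds a graph $F$ on $X$, starting with no edges. Some vertices outside $X$ are designated \emph{eligible}. Scan all vertices outside $X$ in a fixed order. Call $y$ \emph{active} if, when it is scanned, two of its listed neighbors are nonadjacent in $F$. If $y$ is active and eligible, it \emph{claims} one such pair, and the pair becomes an edge of $F$.

Only the eligible vertices need to be examined to compute $F$. If there are $e$ of them, this takes $O(|V(Q)|+k^2e)$ time: we first radix sort their listed pairs, so that equal pairs share one flag.

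\begin{lemma}\label{lem:claim}
If $\tw(Q)\le k$, then $F$ is $k$-degenerate. If $F$ is $k$-degenerate, then every inactive vertex has at most $k+1$ neighbors in $Q$, and they form a clique of $F$.
\end{lemma}

\begin{proof}
Contracting each claimer into one end of its pair shows that $F$ is a minor of $Q$, which gives the first statement. The listed neighbors of an inactive vertex form a clique of $F$. A $k$-degenerate graph has no clique of size $k+2$, so the list contains all the neighbors.
\end{proof}

The third condition lets us replace parts of $G$ by cliques.

\begin{definition}
A \emph{division} of $G$ consists of a set $X\subseteq V$ and a family of \emph{pieces} $(I,T)$. The \emph{interiors} $I$ partition $V\setminus X$, and each \emph{boundary} $T$ satisfies $N(I)\subseteq T\subseteq X$. The \emph{graph of a piece} has vertex set $I\cup T$ and contains the edges of $G$ with an end in $I$. A separation $(A,S,B)$ of this graph is \emph{sparse} if
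\[
|S|<\min(|T\setminus A|,\,|T\setminus B|).
\]
A piece with no sparse separation is \emph{well-linked}. The \emph{skeleton} $G^*$ of the division is obtained from $G[X]$ by making every boundary a clique.
\end{definition}

This form of well-linkedness, and its enforcement by repeated splitting, appear in the work of Robertson and Seymour~\cite{RS} and of Korhonen~\cite{KorDyn}.

\begin{lemma}\label{lem:skeleton}
If $\tw(G)\le k$ and all pieces are well-linked, then $\tw(G^*)\le4k+4$.
\end{lemma}

\begin{proof}
Put $\kappa=k+1$. We first show that every $W\subseteq X$ has a $\frac23$-separator in $G^*$ of size at most $\kappa$. Take the separation $(A,S,B)$ of $G$ given by Lemma~\ref{lem:sep}. Its restriction to the graph of a piece $(I,T)$ is not sparse. Subtracting $|S\cap T|$ from both sides of the resulting inequality gives
\[
|S\cap I|\ge\min(|T\cap A|,\,|T\cap B|).
\]
Let $S^*$ consist of $S\cap X$ and, for every piece, the smaller of $T\cap A$ and $T\cap B$. The interiors are disjoint, so $|S^*|\le|S|\le\kappa$. No boundary meets both $A\setminus S^*$ and $B\setminus S^*$. Hence every component of $G^*-S^*$ lies in $A$ or in $B$, and $S^*$ is the required separator.

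Now decompose $G^*$ recursively, starting with its components. Let $C$ be a connected set of $G^*$ with $|N(C)|\le3\kappa$. Choose $v\in C$, put $W=N(C)\cup\{v\}$, and take $S^*$ as above. Create the bag $W\cup(S^*\cap C)$, of size at most $4\kappa+1$. Recurse on the components $C'$ that remain of $C$ when this bag is removed. Each $C'$ lies in one component $D$ of $G^*-S^*$, and $N(C')\subseteq S^*\cup(W\cap D)$. Therefore
\[
|N(C')|\le\kappa+\left\lfloor\tfrac23(3\kappa+1)\right\rfloor=3\kappa .
\]
Since $N(C')$ is contained in the new bag, the bags form a tree decomposition of width at most $4\kappa$.
\end{proof}

\subsection{Obtaining a Rough Decomposition}\label{sec:rough}

Bodlaender~\cite{Bod} showed that it suffices to be able to improve a given decomposition. We use the following variant of his reduction.

\begin{lemma}\label{lem:shrink}
In $O(k^2n)$ time we can either reject, or find a minor $G'$ of $G$ with at most $3n/4$ vertices. Any decomposition of $G'$ with $O(n)$ nodes and bags of size at most $b$ can then be turned, in $w^{O(1)}n$ time, into a decomposition of $G$ with bags of size at most $w$.
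\end{lemma}

\begin{proof}
Find a maximal matching. If it has at least $n/4$ edges, contract them to obtain $G'$. Undoing the contractions at most doubles each bag.

Otherwise the matched vertices form a vertex cover $X$ with $|X|<n/2$. Run the claiming process with all vertices outside $X$ eligible, and reject unless $F$ is $k$-degenerate. Order $X$ as in (F1). To obtain $G'$, contract each claimer into the earlier end of its pair, and delete the inactive vertices. Then $G'$ has vertex set $X$ and contains $F$.

At most $k$ claimers are contracted into any one vertex, so undoing the contractions gives bags of size at most $(k+1)b=w$. By Lemma~\ref{lem:claim} and (F2), the neighbors of each inactive vertex $y$ lie in a common bag. Attach to it a new bag consisting of $y$ and its at most $k+1$ neighbors.
\end{proof}

An \emph{improvement step} takes a graph with a decomposition of width at most $w$, and either rejects or returns a decomposition with bags of size at most $b$. Given such a step, we solve the original problem as follows. If $n\le b$, return one bag. Otherwise apply Lemma~\ref{lem:shrink}, solve $G'$ recursively, reduce the number of nodes by (F4), lift the result to $G$, and improve it.

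All graphs that occur are minors of the input, so a rejection at any level is valid for the input. Their vertex counts decrease geometrically. Thus there are $O(\log n)$ improvement steps, on $O(n)$ vertices in total. From now on we assume that $G$ comes with a \emph{rough decomposition} of width at most $w$.

\subsection{Finding Separators}

\begin{definition}
Let $T\subseteq Z\subseteq V(H)$. The set $Z$ \emph{covers} $T$ if, for every separation $(A,S,B)$ of $H$, there is a separation $(A',S',B')$ with
\[
S'\subseteq Z,\qquad |S'|\le|S|,\qquad A'\cap T\subseteq A,\qquad B'\cap T\subseteq B.
\]
In that case $\torso(H,Z)$ is called a \emph{sketch} of $(H,T)$.
\end{definition}

In words, the separator can be moved into $Z$ at no cost, while each vertex of $T$ either stays in its part or enters the separator.

The set $Z$ of Theorem~\ref{thm:KW} covers $T$. Indeed, $S\setminus T$ is a cut between $T\cap A$ and $T\cap B$ in $H-(T\cap S)$. Let $S'$ be the union of $T\cap S$ and a minimum such cut inside $Z$. Let $A'$ be the union of the components of $H-S'$ that meet $T\cap A$, and let $B'$ be the rest.

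\paragraph{The table.}
We shall meet three problems on graphs with $w^{O(1)}$ vertices and a distinguished vertex set. They are to find a smallest covering set, a $\frac23$-separator of size at most $k+1$, and a sparse separation. Exhaustive search solves each of them in $2^{w^{O(1)}}$ time and polynomial space.

To solve such a problem \emph{by table}, we number the vertices consecutively and look up the adjacency matrix and the distinguished set in a trie. We run the search only if the answer is not yet stored. A lookup takes $w^{O(1)}$ time. There are $2^{w^{O(1)}}$ possible keys, so all searches in the entire run of the algorithm take $2^{w^{O(1)}}$ time together. We call this the \emph{table time} and count it separately.

\begin{lemma}\label{lem:sketch}
Let $H$ be an $h$-vertex subgraph of $G$, and let $W\subseteq V(H)$ with $|W|\le2w+2$. A sketch of $(H,W)$ with $O(w^3)$ vertices can be computed in $w^{O(1)}h+O(h\log h)$ time, plus $O(h)$ computations of covering sets as in Theorem~\ref{thm:KW}, each in a graph with $O(w^3)$ vertices.
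\end{lemma}

\begin{proof}
Add $W$ to every bag of the decomposition inherited by $H$. The bags now have size $O(w)$. Assign each edge to one bag containing its ends, and process the nodes from the leaves up.

At a node with bag $T$, let $J_1$ be the union of the vertex set $T$, the edges assigned to the node, and the graphs returned by its at most two children. Find a set $Z_1$ of $O(w^3)$ vertices that covers $T$ in $J_1$, and return $\torso(J_1,Z_1)$. Each graph $J_1$ has $O(w^3)$ vertices, which gives the time bound.

At any moment, let $J$ be the union of the returned graphs not yet used by a parent, together with the bags and edges of the unprocessed nodes. We claim that $J$ is always a sketch of $(H,W)$. Initially $J=H$, and at the end $J$ is the graph returned by the root.

Consider one step. Write $J=J_1\cup J_2$, where $J_2$ is the part contributed from outside the subtree of the current node. Then $V(J_1)\cap V(J_2)\subseteq T\subseteq Z_1$. With $Z'=Z_1\cup V(J_2)$, the step replaces $J$ by
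\[
\torso(J_1,Z_1)\cup J_2=\torso(J,Z')=\torso(H,Z').
\]
To see that $Z'$ covers $W$, take any separation of $H$. By induction, move its separator into $V(J)$ and restrict it to $J$. Next replace its restriction to $J_1$ by one whose separator lies in $Z_1$, and leave the vertices outside $J_1$ where they are. Vertices of $T$ stay in their parts or enter the separator, so no edge of $J_2$ joins the two sides. We therefore have a separation of $J$, which we extend to $H$. Its separator lies in $Z'$ and its order has not increased. Since $W\subseteq T$, every vertex of $W$ has stayed in its part or entered the separator.
\end{proof}

Let $H$ be an $h$-vertex subgraph of $G$ and let $W\subseteq V(H)$ with $|W|\le w+1$. The procedure \textsc{Separate}$(H,W)$ either rejects or returns a $\frac34$-separator of $W$ in $H$ of size at most $s$. For empty $W$ it returns the empty set.

\begin{lemma}\label{lem:separate}
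\textsc{Separate} can be implemented in each of the following ways.
\begin{itemize}
\item[(a)] Deterministically with $s=k+1$, in $(w\log 2h)^{O(1)}h$ time apart from the table time.
\item[(b)] With $s=O(k\sqrt{\log k})$, in $(w\log(2h/\delta))^{O(1)}h$ time. The only possible error is a false rejection, which has probability at most $\delta$.
\item[(c)] Deterministically with $s=O(k\log k)$, in $(w\log 2h)^{O(1)}h$ time.
\end{itemize}
Implementations (b) and (c) do not use the table.
\end{lemma}

\begin{proof}
Suppose $\tw(G)\le k$. By Lemma~\ref{lem:sep} and the definition of covering, $W$ has a $\frac23$-separator of size at most $k+1$ in every sketch of $(H,W)$. In the other direction, for any $Z\supseteq W$, an $\alpha$-separator of $W$ in $\torso(H,Z)$ is one in $H$.

For (a), compute the sketch of Lemma~\ref{lem:sketch}, finding the covering sets by table. Then find the separator in the sketch by table, and reject if there is none.

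For (b), find the covering sets with the algorithm of Theorem~\ref{thm:KW}, with total failure probability at most $\delta/2$. Run the algorithm of Theorem~\ref{thm:FHL} on the sketch $\lceil\log_2(2/\delta)\rceil$ times. Check each output, and reject if none is a $\frac34$-separator of size at most $s$. Even if a set fails to cover, the computed graph is a torso of $H$ containing $W$, so a returned separator is always valid.

For (c), we compute a spreading metric by multiplicative updates and round it by region growing. Both techniques are standard~\cite{LR,GVY,ENRS}; we give the details because we need the time bound.

Put $\kappa=k+1$. Give each vertex a length $\ell(v)$, initially $1$. Write $L=\ell(V(H))$ and $\Delta=L/(16\kappa)$ for the current lengths. The length of a path is the sum of the lengths of its vertices, including its ends. While some $a\in W$ has more than $\frac34|W|$ vertices of $W$ within distance $\Delta$, perform the following round. Choose a shortest path from $a$ to each of these vertices. Let $f(v)$ be the number of chosen paths through $v$, divided by $|W|$, and multiply each $\ell(v)$ by $1+f(v)$.

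A round increases $L$ by $\sum_vf(v)\ell(v)\le\Delta$. If $\tw(G)\le k$, let $S_0$ be a $\frac12$-separator of $W$ of size at most $\kappa$. At least $|W|/4$ of the chosen paths meet $S_0$, so the round multiplies $\prod_{v\in S_0}\ell(v)$ by at least $5/4$. After $j$ rounds,
\[
(5/4)^j\le L^\kappa\le h^\kappa e^{j/16},
\]
and hence $j\le7\kappa\ln h$. We reject if more rounds are needed.

Now fix the final lengths and delete regions from $H$ until no vertex of $W$ is left. Choose a remaining $a\in W$, and let $d(v)$ be the distance from $a$ to $v$ in the remaining graph. For $0\le\rho\le\Delta$ put
\[
B_\rho=\{v:d(v)\le\rho\},\qquad
S_\rho=\{v:d(v)-\ell(v)\le\rho<d(v)\}.
\]
The set $B_\rho\cup S_\rho$ contains $a$ and all remaining neighbors of $B_\rho$. The function $\mu(\rho)=L/|W|+\int_0^\rho|S_\tau|\,d\tau$ satisfies $\mu(\rho)\le L/|W|+\ell(B_\rho\cup S_\rho)$. Consequently
\[
\int_0^\Delta\frac{|S_\rho|}{\mu(\rho)}\,d\rho
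=\ln\frac{\mu(\Delta)}{\mu(0)}\le\ln(|W|+1),
\]
and some $\rho$ satisfies
\[
\frac{|S_\rho|}{L/|W|+\ell(B_\rho\cup S_\rho)}\le\frac{\ln(|W|+1)}{\Delta}.
\]
The left side changes at no more than $2h$ values of $\rho$, so we can minimize it by a sweep. Add $S_\rho$ to the separator and delete $B_\rho\cup S_\rho$.

There are at most $|W|$ regions and they are disjoint. The separator therefore has size at most
\[
\frac{2L\ln(|W|+1)}{\Delta}\le32\kappa\ln(w+2).
\]
Since $w=10\kappa s$, this is at most $s$ for a suitable $s=O(k\log k)$. After the separator is removed from $H$, each component that meets $W$ lies in one of the sets $B_\rho$. It is then within distance $\Delta$ of a vertex of $W$, and so contains at most $\frac34|W|$ vertices of $W$.

Finally, $H$ has at most $wh$ edges. We perform $(w\log2h)^{O(1)}$ shortest-path computations and sweeps, on rational numbers with $(w\log2h)^{O(1)}$ bits.
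\end{proof}

\subsection{The Decomposition Algorithm}

\paragraph{Discussion.}
A subproblem is a connected set $C$, and its boundary is $N(C)$. One separator per call balances the boundary and keeps the bags small. For the running time, the size of $C$ must decrease as well. We cannot balance all of $C$ directly, because \textsc{Separate} accepts only small sets $W$. A bag of the rough decomposition does balance $C$, but it is too large to put in the output. So we mark its vertices and use a second separator to balance the marked vertices. After $O(\log w)$ levels no subproblem contains a marked vertex, and by then its size has been halved.

The procedure appears in Fig.~\ref{fig:decompose}. Its second argument $R\subseteq C$ is the set of marked vertices.

\begin{figure}[htbp]
\begin{center}
\fbox{\parbox{0.92\textwidth}{
\textsc{Decompose}$(C,R)$ \ --- \ \emph{Find a tree decomposition of $G[C\cup N(C)]$.}
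\begin{enumerate}
\item Let $H$ be the graph on $C\cup N(C)$ formed by the edges with an end in $C$.
\item \textbf{If} $R=\emptyset$ \textbf{then} let $R$ be a bag of the decomposition inherited by $G[C]$ that is a $\frac12$-separator of $C$ in $G[C]$.
\item Let $S=\textsc{Separate}(H,N(C))\cup\textsc{Separate}(H,R)$.
\item For each component $C'$ of $G[C\setminus S]$, call \textsc{Decompose}$(C',R\cap C')$.
\item Create a root with bag $N(C)\cup S$ and attach the trees from Line~4 below it. \textbf{Return} this tree.
\end{enumerate}}}
\end{center}
\caption{The recursive procedure. If \textsc{Separate} rejects, so does the whole algorithm.}
\label{fig:decompose}
\end{figure}

\paragraph{Analysis.}
The bound on the bags comes from the same recurrence as the bound on the load in~\cite{KRY}.

\begin{theorem}[Performance]\label{thm:decompose}
Let $C$ be a nonempty connected set with $|N(C)|\le8s$. Unless it rejects, \textsc{Decompose}$(C,\emptyset)$ returns a tree decomposition of $G[C\cup N(C)]$ with bags of size at most $10s$, whose root bag contains $N(C)$. The recursion has depth $O(\log w\cdot\log2|C|)$.
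\end{theorem}

\begin{proof}
Consider a call with $|N(C)|\le8s$ and a component $C'$ in Line~4. We have $|S|\le2s$ and $N(C')\subseteq N(C)\cup S$. The vertices of $N(C')\setminus S$ belong to $N(C)$ and lie in the component of $H-S$ that contains $C'$. Thus
\[
|N(C')|\le\tfrac34|N(C)|+2s\le8s.
\]
By induction, every call has a boundary of size at most $8s$ and creates a bag of size at most $10s$. Since $8s\le w$ and $|R|\le w+1$, the calls to \textsc{Separate} are legal.

We also have $|R\cap C'|\le\frac34|R|$. Suppose Line~2 chooses a bag $R_0$ for a set $C_0$. On every branch of the recursion, the marked set becomes empty within $O(\log w)$ levels. The current set is then a connected subset of $C_0\setminus R_0$, and so has at most $|C_0|/2$ vertices. This proves the depth bound.

Finally, each vertex and edge of $G[C\cup N(C)]$ lies inside the root bag or inside some $C'\cup N(C')$. The subtree for $C'$ shares only vertices of $N(C')$ with the rest of the tree, and these lie in both its root bag and the new one. Hence the result is a tree decomposition.
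\end{proof}

\begin{lemma}\label{lem:time}
With implementation (a) or (c), the call in Theorem~\ref{thm:decompose} takes $(w\log2|C|)^{O(1)}|C|$ time, apart from any table time. With (b), there is an additional factor $(\log(2/\delta))^{O(1)}$.
\end{lemma}

\begin{proof}
In a call for a set $C'$, the graph $H$ has at most $(8s+1)|C'|$ vertices and at most $w$ times as many edges. It is built by scanning only the adjacency lists of $C'$. By (F3), (F4) and Lemma~\ref{lem:separate}, the call takes $(w\log2|C|)^{O(1)}|C'|$ time excluding its recursive calls, with the stated additional factor in case (b). The sets at any one depth are disjoint. Now sum over the depths.
\end{proof}

\begin{corollary}\label{cor:near}
Given only $G$ and $k$, in $(k\log n)^{O(1)}n$ time we can deterministically reject or find a decomposition of width $O(k\log k)$. Within the same time we can reject or find a decomposition of width $O(k\sqrt{\log k})$, where a false rejection has probability at most $1/n$.
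\end{corollary}

\begin{proof}
Use the reduction of Section~\ref{sec:rough}. As the improvement step, call \textsc{Decompose}$(C,\emptyset)$ on each component $C$ of the graph, with implementation (c) or (b), and join the resulting trees. There are $n^{O(1)}$ calls to \textsc{Separate} in all, so in case (b) it suffices to take $1/\delta$ polynomial in $n$.
\end{proof}

\subsection{Removing the Logarithmic Factors}

\paragraph{Discussion.}
By Lemma~\ref{lem:time}, \textsc{Decompose} spends $w^{O(1)}$ time per vertex on sets of size $2^{O(w)}$. The rough decomposition easily yields a division into pieces of that size. However, its skeleton may have treewidth of order $w$, and then nothing would be gained. We therefore split the pieces until Lemma~\ref{lem:skeleton} applies. Each split makes the boundary smaller, so the number of splits of a piece depends on $w$ and not on the size of its interior. This keeps the skeleton exponentially smaller than $G$.

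Fig.~\ref{fig:improve} gives the resulting improvement step. It uses implementation (a), so $s=k+1$. It also uses a parameter $r=2^{cw}$, where $c$ is an absolute constant fixed below.

\begin{figure}[htbp]
\begin{center}
\fbox{\parbox{0.92\textwidth}{
\textsc{Improve}$(G)$ \ --- \ \emph{Reduce the width from $w$ to $10k+9$.}
\begin{enumerate}
\item Find a division with $|X|=O(wn/r)$ and $O(n/r+1)$ pieces, each satisfying $|I|\le(w+1)r$ and $|T|\le2w+2$.
\item \textbf{While} some piece $(I,T)$ has a sparse separation $(A,S,B)$, add $S$ to $X$ and replace the piece by
\[
(I\cap A,\,(T\cap A)\cup S)\quad\text{and}\quad(I\cap B,\,(T\cap B)\cup S).
\]
\item \textbf{If} some boundary has more than $4k+5$ vertices \textbf{then} reject.
\item Apply Theorem~\ref{thm:Kor} to the skeleton $G^*$ with $t=4k+4$. Reject if it reports $\tw(G^*)>t$.
\item For each component $C$ of $G-X$, attach \textsc{Decompose}$(C,\emptyset)$ to a bag from Line~4 that contains $N(C)$. \textbf{Return} the resulting tree.
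\end{enumerate}}}
\end{center}
\caption{The improvement step for large graphs. Pieces with empty interior are discarded as they arise.}
\label{fig:improve}
\end{figure}

\paragraph{Analysis.}
We first bound the cost of \textsc{Improve}, and then combine it with Corollary~\ref{cor:near}.

\begin{theorem}\label{thm:constant}
Given $G$ and $k$, a deterministic algorithm running in $k^{O(1)}n+2^{k^{O(1)}}$ time either finds a tree decomposition of width at most $10k+9$ or correctly reports that $\tw(G)>k$.
\end{theorem}

\begin{proof}
Use the reduction of Section~\ref{sec:rough} with \textsc{Improve} as the improvement step.

\emph{Correctness.} Line~2 maintains a division, since $N(I\cap A)\subseteq(T\cap A)\cup S$ and likewise for $B$. When it ends, all pieces are well-linked. If $\tw(G)\le k$, then $\tw(G^*)\le4k+4$ by Lemma~\ref{lem:skeleton}. Boundaries are cliques of $G^*$, so neither Line~3 nor Line~4 rejects in that case.

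The bags found in Line~4 have size at most $8k+10$. Each component $C$ of $G-X$ lies in the interior of one piece. Hence $N(C)$ is a clique of $G^*$ with at most $4k+5\le8s$ vertices. By (F2) and Theorem~\ref{thm:decompose}, Line~5 either rejects correctly or produces a decomposition of $G$ with bags of size at most $10k+10$.

\emph{Line 1.} By (F4), take a rooted binary rough decomposition with $O(n)$ nodes. Working from the leaves up, select a node whenever its remaining subtree has at least $r$ nodes, and set that subtree aside. This selects $O(n/r)$ nodes. Close the selected set under lowest common ancestors, which at most doubles it. The unselected nodes now form $O(n/r+1)$ subtrees. Each has fewer than $r$ nodes and is adjacent to at most two selected nodes.

Let $X$ be the union of the selected bags. For each unselected subtree, let $I$ consist of the vertices of its bags that are not in $X$, and let $T$ be the union of the adjacent selected bags. This is a division with the stated bounds, and it is found in $w^{O(1)}n$ time.

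\emph{Line 2.} To test a piece, compute a sketch of its graph with respect to $T$ by Lemma~\ref{lem:sketch}, using the table. Then look by table for a separation of the sketch that is sparse with respect to $T$. Such a separation extends to a sparse separation of the piece. Conversely, moving a separator into a covering set does not increase $|S|$, and does not decrease $|T\setminus A|$ or $|T\setminus B|$. So if the piece has a sparse separation, the sketch has one too. Since $\log|I|=O(w)$, the test takes $w^{O(1)}|I|$ time.

After a split, the first new boundary has size
\[
|T\cap A|+|S|<|T\cap A|+|T\setminus A|=|T|,
\]
and the same holds for the second. The splits of an initial piece thus form a binary tree of depth at most $2w+2$. The interiors at each depth are disjoint, so Line~2 takes $w^{O(1)}n$ time. An initial piece undergoes at most $2^{2w+2}$ splits, each of which adds at most $2w+2$ vertices to $X$. At the end, therefore,
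\[
|X|\le(n/r+1)\,2^{O(w)},
\]
where the implied constant does not depend on $c$.

\emph{Lines 3--5.} There are at most $n$ pieces, so $G^*$ can be built in $w^{O(1)}n$ time, with duplicate edges removed by radix sorting. The algorithm of Theorem~\ref{thm:Kor} takes time $2^{O(k)}|X|\le(n/r+1)2^{c'w}$, for an absolute constant $c'$ independent of $c$. We choose $c=c'$, and this becomes $n+2^{cw}$. In Line~5 every component satisfies $\log|C|=O(w)$. By Lemma~\ref{lem:time}, all calls together take $w^{O(1)}n$ time.

Summed over all improvement steps, the time is $w^{O(1)}n+2^{cw}\cdot O(\log n)$, plus the table time $2^{w^{O(1)}}$. Since $2^{cw}\log n\le2^{2cw}+\log^2n$ and $w=10(k+1)^2$, the theorem follows.
\end{proof}

\begin{theorem}\label{thm:main}
Given an $n$-vertex graph $G$ and an integer $k\ge2$, a deterministic algorithm running in $k^{O(1)}n$ time either finds a tree decomposition of width $O(k\log k)$ or correctly reports that $\tw(G)>k$.

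A randomized algorithm running in $k^{O(1)}n$ time either finds a tree decomposition of width $O(k\sqrt{\log k})$ or rejects. If $\tw(G)\le k$, it rejects with probability at most $1/n$.
\end{theorem}

\begin{proof}
Fix a constant $a$ such that the second term of the running time in Theorem~\ref{thm:constant} is at most $2^{k^a}$. If $\log_2n\ge k^a$, that term is at most $n$, and we use Theorem~\ref{thm:constant}. Otherwise $(k\log n)^{O(1)}=k^{O(1)}$, and we use Corollary~\ref{cor:near}.
\end{proof}

\noindent
\textbf{Note:} If $k$ is not given, trying $k=2,4,8,\ldots$ gives the same width and time bounds in terms of $\tw(G)$, with high probability in the randomized case. The factor $\sqrt{\log k}$ enters only through Theorem~\ref{thm:FHL}, applied to graphs with $k^{O(1)}$ vertices. Any better polynomial-time guarantee for that separator problem would carry over to Theorem~\ref{thm:main}.

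\section{Truly Linear Problem}\label{sec:linear}

In this section we remove $k$ from the running time, at the price of a larger width. The plan follows Korhonen, Lokshtanov and Saurabh~\cite{KLS}: shrink the graph until a slower algorithm becomes affordable. They shrink by a factor exponential in $k$. With Theorem~\ref{thm:main} a polynomial factor is enough, but the shrinking must now change the treewidth only polynomially.

The claiming process has this property, but it spends up to $O(k^2)$ time on each eligible vertex. We therefore make only a random sample eligible. The analysis of the sample is modeled on that of Karger, Klein and Tarjan~\cite{KKT} for minimum spanning trees.

Let $\sigma=k^{\gamma+3}$, where $\gamma$ is an absolute constant fixed below. If $n<\sigma$, we return a single bag. Otherwise we perform four steps.

\paragraph{Step 1: contraction.}
Compute a depth-first search forest of $G$. Working from the leaves up, call a vertex a \emph{hub} if its remaining subtree has at least $\sigma$ vertices, and set that subtree aside. There are at most $n/\sigma$ hubs. Deleting them from the forest leaves connected \emph{fragments} with fewer than $\sigma$ vertices each.

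Let $Q$ be the simple graph obtained from $G$ by contracting every fragment. Let $X\subseteq V(Q)$ consist of the hubs and of the fragments that contain the parent of a hub. Then $|X|\le2n/\sigma$. Every other fragment contains all descendants of its top vertex. Each edge of $G$ joins an ancestor to a descendant, so no two such fragments are adjacent. Hence $X$ is a vertex cover of $Q$. This step takes $O(n+m)$ time.

\paragraph{Step 2: sampling.}
Let $p$ be a power of two with $1/(2k^2)\le p\le1/k^2$. Make each vertex of $Q$ outside $X$ eligible independently with probability $p$, and compute the graph $F$ of the claiming process. The expected time is $O(n)$. Reject if $F$ is not $k$-degenerate; this is correct by Lemma~\ref{lem:claim}.

Order $X$ as in (F1). Let $K_x$ consist of $x$ and its later neighbors in $F$, so that $|K_x|\le k+1$. Call a vertex $y\notin X$ \emph{absorbed} if it is isolated in $Q$, or if all its neighbors lie in $K_x$, where $x$ is its earliest neighbor. To find the absorbed vertices, group the vertices $y$ by their earliest neighbor and mark each set $K_x$ once. This takes $O(n+m+k|X|)=O(n+m)$ time.

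Let $Q'$ be obtained from $Q$ by deleting the absorbed vertices and making every $K_x$ a clique. It is built in $O(n+m+k^2|X|)=O(n+m)$ time. Let $n'$ be its number of vertices, with $n'=0$ if we have rejected.

\begin{lemma}\label{lem:sample}
We have $\mathbb E[n']=O(k^3n/\sigma)$. If $\tw(G)\le k$, then $\tw(Q')\le3(k+1)^2$.
\end{lemma}

\begin{proof}
Reveal whether a vertex is eligible only when it is scanned. Each active vertex then makes a claim with probability $p$, independently of the past. Count the active vertices until claim number $k|X|+1$ is made or the scan ends. The expected count is at most $(k|X|+1)/p$.

If we do not reject, then $F$ has at most $k|X|$ edges, so all active vertices are counted. Moreover, the neighbors of an inactive vertex form a clique of $F$ by Lemma~\ref{lem:claim}, so every inactive vertex is absorbed. Therefore
\[
\mathbb E[n']\le|X|+(k|X|+1)/p=O(k^3n/\sigma).
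\]

For the second statement, take a decomposition of the minor $Q$ with bags of size at most $k+1$. For each claimer $y$, add its claimed pair to all bags containing $y$. The result is a tree decomposition, since both added vertices already share a bag with $y$. Its bags have size at most $3(k+1)$, and every edge of $F$ lies in a bag. Next, simultaneously for all $x\in X$, add $K_x$ to all bags containing $x$. This is valid for the same reason. The bags now have size at most $3(k+1)^2$, and every edge of $Q'$ lies in one of them.
\end{proof}

\paragraph{Step 3: decomposition.}
Apply the deterministic algorithm of Theorem~\ref{thm:main} to $Q'$ with parameter $3(k+1)^2$, and reject if it rejects. By (F4), we obtain a binary decomposition of $Q'$ with $O(n')$ nodes and bags of size at most $\beta=O(k^2\log k)$.

Expanding the fragments in these bags could make the output too long, so we first merge bags. Put $g=k^3\beta$. Working from the leaves up, cut the edge above a node whenever its remaining subtree has at least $g$ nodes. This cuts $O(n'/g)$ edges and leaves subtrees with at most $2g$ nodes. Merge each subtree into one bag.

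The whole step takes $O(k^\gamma n')$ time, for an absolute constant $\gamma$ that does not depend on $\sigma$. This fixes $\gamma$. By Lemma~\ref{lem:sample}, the expected time is $O(k^{\gamma+3}n/\sigma)=O(n)$.

\paragraph{Step 4: expansion.}
In every bag, replace each fragment by its vertices. The bags then have size at most $2g\beta\sigma=k^{O(1)}$. A vertex of $Q'$ occurs in one merged bag, and in one more for each cut edge whose two end bags both contained it. The total size of the expanded bags is therefore at most
\[
n+O(n'/g)\cdot\beta\sigma=n+O(n'\sigma/k^3),
\]
which has expectation $O(n)$.

It remains to insert the absorbed fragments. For each of them, create a bag consisting of its vertices and their neighbors in $G$. Attach it to the expansion of a bag containing the corresponding clique $K_x$, or to any bag if the fragment has no neighbors. By (F2), one such bag can be found for every $x$ in total time $O(n+k|X|)$. The new bags have size at most $(k+2)\sigma$ and total size $O(n+m)$. The result is a tree decomposition of $G$, and we have proved the following.

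\begin{theorem}
Given a graph $G$ with $n$ vertices and $m$ edges and an integer $k\ge2$, a randomized algorithm either outputs a tree decomposition of width $k^{O(1)}$ or correctly reports that $\tw(G)>k$. Its expected running time is $O(n+m)$, with a constant independent of $k$.
\end{theorem}

We leave open whether this theorem can be derandomized, and whether width $k(\log k)^{O(1)}$ is attainable in $O(n+m)$ time.

\end{document}
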